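\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ha}{\mathcal H}
\newcommand{\mob}{\mathfrak m}
\newcommand{\bH}{\mathbf H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\tilt}{\mathsf t}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\title{Multiplicity one for anisotropic mean curvature flow of surfaces}
\author{Claude}
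\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study closed embedded surfaces in $\R^3$ moving by anisotropic mean curvature, up to the first singular time. For every smooth elliptic surface tension with natural mobility we prove a dichotomy: either the area ratios are unbounded, or every blow-up limit has multiplicity one and no surface energy is lost at the singular time. We exclude the first alternative when surface tension and mobility lie in a neighborhood of the Euclidean norm which depends only on the entropy and the genus of the initial surface. Hence the anisotropic form of Ilmanen's multiplicity one conjecture holds unconditionally for an open set of evolution laws. The dichotomy is proved without any monotonicity formula, by showing that the multiplicity is a subsolution of the linearized flow. To our knowledge, this is the first multiplicity one theorem for anisotropic flows of surfaces that assumes neither a curvature sign nor a symmetry.
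\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider bounded open sets $E(t)\subset\R^3$, $0\le t<T<\infty$, whose boundaries $M_t$ are smooth, embedded, and move according to
\begin{equation}\label{law}
v=-\mob(\nu)H^\phi,\qquad H^\phi=\Div_{M_t}D\phi(\nu).
\end{equation}
Here $\nu$ is the outer normal and $v$ the normal velocity. The surface tension $\phi$ is an \emph{elliptic norm}: it is smooth away from the origin and $D^2\phi(\nu)>0$ on $\nu^\perp$. The mobility $\mob$ is a norm, smooth away from the origin, and the choice $\mob=\phi$ is called \emph{natural}. Equation \eqref{law} is a gradient flow of the anisotropic perimeter $P^\phi(E)=\int_{\pa^*E}\phi(\nu)\,d\Ha^2$. We ask whether several sheets of $M_t$ can merge when a singularity forms.

\subsection{Weak solutions and hidden multiplicity}
Merging of sheets is the basic obstruction in the weak theories of \eqref{law}. It is the reason why the limits of the time-discrete scheme of \cite{ATW,LS} were shown in \cite{LS} to solve the equation only under an assumption of perimeter convergence, and why Brakke's regularity theorem \cite{Bra} assumes unit density. Ilmanen \cite{Ilm94} constructed unit-density Brakke flows for non-fattening data in the isotropic case. Antonini, De Rosa, Morini and Stuvard \cite{ADMS} have now done so for all strictly convex $C^1$ surface tensions. Their flow has unit density at almost every time. This property is not inherited by limits of rescalings, so it says nothing about the singularities themselves. Their dissipation measure is also allowed to charge single times.

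For isotropic flows in $\R^3$, Ilmanen \cite{Ilm95} conjectured that tangent flows have multiplicity one. Li and Wang \cite{LW} proved this under a type I bound on the mean curvature. Bamler and Kleiner \cite{BK} proved the full conjecture, for all blow-up limits and also past the first singular time. Another proof at the first singular time has just appeared in \cite{new}.

\subsection{The missing monotonicity formula}
The proof in \cite{BK} rests on two ideas which we also use: the distance between neighboring sheets is a supersolution of a heat equation, and the necks which join the sheets have small capacity. It also uses Huisken's formula \cite{Hui90} in three ways. The formula bounds the area ratios, it supplies a weight against which to integrate, and it shows that sudden cancellations of sheets occur at few scales. No such formula is available for \eqref{law}, and by Allard \cite{All74} its stationary counterpart characterizes ellipsoidal norms. In particular, there is no reason for blow-up limits to be self-similar.

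\subsection{Main results}
We say that the flow has \emph{area ratios at most $N$} if
\begin{equation}\label{ratio}
\Ha^2(M_t\cap B_r(x))\le Nr^2\qquad\text{for all }x\in\R^3,\ r>0,\ t\in[0,T).
\end{equation}
A \emph{blow-up sequence} has the form $E^j(t)=r_j^{-1}(E(t_j+r_j^2t)-x_j)$, with $r_j\to0$ and arbitrary $x_j\in\R^3$, $t_j\in(0,T]$. Condition \eqref{ratio} holds for some $N$ exactly when all blow-up sequences have locally bounded area, that is, when all blow-up limits exist. We write $|A|$ for the size of the second fundamental form. The genus of a disconnected surface is the sum over its components.

\begin{theoremletter}[Multiplicity one]\label{A}
Let $\phi$ be an elliptic norm, and let $M_t$ solve \eqref{law} with $\mob=\phi$. Assume that \eqref{ratio} holds for some $N$. Then:
\begin{itemize}
\item[(a)] There is $\e_0>0$ such that, for all $t<T$, $x\in M_t$ and $r\le\e_0$,
\[
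\int_{M_t\cap B_r(x)}|A|^2\le\e_0\quad\Longrightarrow\quad \Ha^2(M_t\cap B_{\e_0r}(x))\le\tfrac32\pi(\e_0r)^2 .
\]
\item[(b)] Every blow-up sequence has a subsequence such that $E^j(t)\to E^\infty(t)$ in $L^1_{\rm loc}$ for all $t$ in the interior of the limiting time interval, and such that, for almost every such $t$, the surfaces $\pa E^j(t)$ converge as varifolds to $\pa^*E^\infty(t)$ with multiplicity one.
\end{itemize}
Given $N$ and $g$, the same conclusions hold for all flows of genus at most $g$ satisfying \eqref{ratio} whose surface tension and mobility lie in a $C^\infty(\mathbb S^2)$-neighborhood of $\phi$ depending only on $\phi,N,g$.
\end{theoremletter}

For natural mobility, the numbers $N$ and $g$ are arbitrary and $\phi$ may be far from Euclidean. Thus a blow-up can have infinite area, but as long as this never happens no blow-up has higher multiplicity.

The second result removes the hypothesis \eqref{ratio} near the isotropic law. Recall that the entropy of a surface is
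\[
\lambda(M)=\sup_{x_0,\,s>0}\frac1{4\pi s}\int_Me^{-|x-x_0|^2/4s}\,d\Ha^2,
\]
and that it is comparable to the supremum of the area ratios.

\begin{theoremletter}[Entropy bound and unconditional multiplicity one]\label{B}
There is a universal constant $C_*$ with the following property. For all $\lambda\ge1$ and $g\ge0$ there is a $C^\infty(\mathbb S^2)$-neighborhood of the Euclidean norm such that, if $\phi$ and $\mob$ belong to it, every solution of \eqref{law} of genus at most $g$ with $\lambda(M_0)\le\lambda$ satisfies
\[
\lambda(M_t)\le C_*(g+1)\lambda\qquad\text{for all }t<T,
\]
together with conclusions \textup{(a)} and \textup{(b)} of Theorem \ref{A}.
\end{theoremletter}

Theorem \ref{B} does not follow from \cite{BK} by continuity. Huisken's formula holds up to a small error at each scale, but these errors add up over infinitely many scales, and by themselves they only give area ratios of order $r^{-\e}$.

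\begin{theoremletter}[No mass drop]\label{C}
In the situation of Theorem \ref{A} or of Theorem \ref{B}, the sets $E(t)$ converge in $L^1$ to a set $E(T)$ as $t\to T$, and
\[
P^\phi(E(T))+\int_0^T\!\!\int_{M_t}\mob(\nu)(H^\phi)^2\,d\Ha^2dt=P^\phi(E(0)).
\]
\end{theoremletter}

In the language of \cite{ADMS}, the dissipation measure does not charge the first singular time. We stress what is not proved here. For $\phi$ far from Euclidean we do not know whether \eqref{ratio} always holds. We do not treat the flow after time $T$, nor non-elliptic surface tensions.

\subsection{Why smoothed densities replace the separation function}
Two-point quantities go back in this subject to Huisken \cite{Hui98} and Andrews \cite{And}. Ours is the convolution $\theta_\delta$ of the surface energy measure with a kernel of width $\delta$. It counts the sheets within distance about $\delta$, and it makes sense whatever the local geometry is. If $L$ is the diffusion operator of the linearized flow, $(\pa_t-L)\theta_\delta$ is quadratic in the curvature and in the relative tilt of the sheets. Its leading term has a sign if the integrals of the kernel over parallel planes form a convex function.

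We use this at two different widths. When $\delta$ is the width of a thin stack of sheets, $\theta_\delta$ is a subsolution up to the energy dissipated in necks. When $\delta$ is much larger, so that we may pass to the limit first, the same dissipation appears with the opposite sign, and the multiplicity is a subsolution. At the largest multiplicity which occurs in any blow-up, the two facts together show that a thin stack was just as thin in the distant past. This contradicts the smoothness of the flow at earlier times.

\medskip\noindent\textbf{Organization of the paper.} Section \ref{s2} collects notation and known tools. Section \ref{s3} contains the two-point identity and a bound on the relative tilt. Section \ref{s4} treats thin stacks and Section \ref{s5} the multiplicity of limit flows. Theorems \ref{A} and \ref{C} are proved in Section \ref{s6}, and Theorem \ref{B} in Section \ref{s7}.

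\section{Notation and Preliminaries}\label{s2}

Until the end of Section \ref{s6} we fix an elliptic norm $\phi$, numbers $N,g$, and pairs $(\phi_i,\mob_i)\to(\phi,\phi)$ in $C^\infty(\mathbb S^2)$. The sequence may be constant. A \emph{flow} is a solution of \eqref{law} for one of these pairs, with $i$ large, genus at most $g$ and area ratios at most $N$. This class is invariant under parabolic rescaling. Geometric quantities on a flow are computed with its own pair, and we often omit the index $i$. Constants $C,c$ depend only on $\phi,N,g$, and further dependences are shown by subscripts.

\subsection{Anisotropic calculus}
We write $D$ for ambient and $\nabla$ for tangential derivatives. Let $\mu$ be the area measure of $M$, and set
\[
\begin{gathered}
\omega=\phi(\nu)\mu,\quad p=\nu/\phi(\nu),\quad n=D\phi(\nu),\quad P=I-n\otimes p,\quad a=D^2\phi(p),\\
S=\nabla n=a\nabla p,\quad H=\tr S=H^\phi,\quad \bH=Hn,\quad h=\mob(\nu)/\phi(\nu),\quad \Pi=\nu\otimes\nu,\quad A=\nabla\Pi .
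\end{gathered}
\]
Then $p\cdot n=1$, the map $P$ is the projection onto $\nu^\perp$ along $n$, and $a$ is positive definite on $\nu^\perp$ with $ap=0$. Hence $\tr S^2\ge c|A|^2$. The quantities $P,a,h$ are smooth functions of $\Pi$, and $h\to1$ in $C^1$ as $i\to\infty$. For tangent fields $X$ put $\Div X=\tr(P\nabla X)=\phi(\nu)^{-1}\Div_M(\phi(\nu)X)$. Then
\begin{equation}\label{div}
\int\Div X\,d\omega=0,\qquad \Div(Pe)=-H\,p\cdot e\quad\text{for constant }e\in\R^3 .
\end{equation}
Let $Lf=\Div(a\nabla f)$. If $f$ is defined on $\R^3$, then
\begin{equation}\label{L}
Lf=a:D^2f+(b-\bH)\cdot Df
\end{equation}
for a tangent vector $b$. Both $b$ and $\bH$ are linear in $A$, with coefficients depending smoothly on $\Pi$.

We parametrize flows so that $\pa_tx=-h\bH$. Then $\pa_t\omega=-hH^2\omega$. Suppose that $h\equiv1$. The Codazzi equations give $(\pa_t-L)\Pi=O(|A|^2)$. Under the variation $x+\delta un$, the first variations of $n$ and $H$ are $-a\nabla u$ and $-Lu-u\tr S^2$, and that of $p$ is the covector which equals $-du$ on $\nu^\perp$ and vanishes on $n$. So the varied surfaces solve the flow up to $O(\delta^2)$ exactly when
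\begin{equation}\label{jac}
\pa_tu=Lu+u\tr S^2 .
\end{equation}

\subsection{Curvature bounds and flat sequences}
The next lemma adapts Ilmanen's local Gauss--Bonnet estimate \cite{Ilm95}.

\begin{lemma}\label{GB}
If $0\le t_2-t_1\le r^2$, then $\int_{t_1}^{t_2}\int_{B_r(x)}|A|^2\,d\omega\,dt\le Cr^2$.
\end{lemma}

\begin{proof}
Let $r=1$, and let $0\le\zeta\le1$ be a smooth cutoff for $B_1(x)$ in $B_2(x)$. We have
\begin{equation}\label{energy}
\frac d{dt}\int\zeta^2d\omega\le-c\int H^2\zeta^2d\omega+C\int|D\zeta|^2d\omega ,
\end{equation}
so $\iint H^2\zeta^2\le C$. Let $\mathsf K$ be the Gauss curvature. For a regular value $s$ of $\zeta^2|_M$, the domain $\Omega=\{\zeta^2>s\}$ satisfies $-\chi(\Omega)\le2g+\#\pa\Omega$. By Gauss--Bonnet and Fenchel's inequality, $-\int_\Omega\mathsf K\,d\mu\le4\pi g+2\int_{\pa\Omega}|\kappa|$, where $\kappa$ is the curvature of $\pa\Omega$ in $\R^3$. Since $|\kappa|\le|A|+|\nabla^2\zeta^2|/|\nabla\zeta^2|$, the coarea formula gives
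\[
-\int\mathsf K\zeta^2d\mu\le4\pi g+C\int\big(|A||D\zeta^2|+|D^2\zeta^2|\big)d\mu .
\]
The form $\det S\,d\omega$ is the pull-back under $\nu$ of a positive $2$-form on $\mathbb S^2$. That form is a positive multiple of the area form plus an exact form. By Stokes' theorem, the last inequality therefore holds for $-\int\det S\,\zeta^2d\omega$ too, with other constants. As $\tr S^2=H^2-2\det S$, we obtain $\int|A|^2\zeta^2\le C\int H^2\zeta^2+C$, and we integrate in time.
\end{proof}

We use the following consequence of Simon's decomposition lemma \cite[Lemma 2.1]{Sim93} and Toro's theorem \cite[Theorem 2.1]{Tor}; see also \cite{MS}. If the area ratios are at most $N$ and $\int_{B_r(x)}|A|^2$ is small, with $x\in M$, then a neighborhood in $M$ of the intrinsic ball of radius $cr$ about $x$ is the image of a planar domain under a diffeomorphism $F$, and $\sup|DF^TDF-I|$ tends to zero with $\int_{B_r(x)}|A|^2$.

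Call a sequence of time slices $M_j\ni0$ \emph{flat} if $\int_{M_j\cap B_R}|A|^2\to0$ for every $R$.

\begin{lemma}\label{flat}
Along a subsequence of a flat sequence, there are finitely many embeddings $F_j^l$ of discs of radius $R_j\to\infty$ into $M_j$, with disjoint images, which cover $M_j\cap B_R$ for every $R$ and large $j$. They satisfy $(DF^l_j)^TDF^l_j\to I$ uniformly, and they converge, locally uniformly and in $W^{1,2}_{\rm loc}$, to isometries onto parallel planes, which need not be distinct.
\end{lemma}

\begin{proof}
Apply the cited result about a bounded sequence of points of $M_j$. The Dirichlet energy of $\nu\circ F_j$ tends to zero locally, so $\nu\circ F_j$ tends to a constant in $L^2_{\rm loc}$. The limit of $F_j$ is thus a $1$-Lipschitz map into a plane. Its Jacobian is $1$ by weak continuity, so it is an isometry and $DF_j$ converges strongly. Now take a maximal family of bounded sequences of base points whose mutual intrinsic distances diverge. By \eqref{ratio} it has at most $N/\pi$ members. Finally, disjoint discs cannot converge locally uniformly to transversal planes.
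\end{proof}

We call these planes, counted with repetition, the \emph{sheets} of the sequence. Suppose that $\delta_j\to0$ and $\delta_j^2\int_U|A|^2\to0$ on an open set $U$. Choose $R_j\to\infty$ with $R_j^3\delta_j^2\int_U|A|^2\to0$ and $R_j\delta_j\to0$. Call $x\in M_j$ a \emph{flat point} at scale $\delta_j$ if $\int_{B_{R_j\delta_j}(x)}|A|^2\le1/R_j$. By a covering argument, the other points have vanishing area in compact subsets of $U$. Any sequence of flat points gives, after rescaling by $\delta_j$, a flat sequence.

\subsection{The adjoint heat equation}
Firester and Tsiamis \cite[Theorem 1.2]{FT} proved the anisotropic Michael--Simon inequality with a constant which is uniform in a $C^1$-neighborhood of any norm; the case near the Euclidean norm is due to De Philippis and Pigati \cite{DPP}. In its functional form \cite[Proposition 2.2]{DPP} it reads $\|f\|_{L^2(\omega)}\le C\int(|\nabla f|+|Hf|)\,d\omega$. With $f=u^2$ and H\"older's inequality it gives
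\begin{equation}\label{nash}
\Big(\int u^2d\omega\Big)^2\le C\Big(\int|u|\,d\omega\Big)^2\int(|\nabla u|^2+H^2u^2)\,d\omega .
\end{equation}

\begin{lemma}\label{heat}
On a flow defined for $t\in[-\tau,0]$, $\tau\le2$, let $w$ solve $\pa_t(w\omega)=-(Lw)\omega$ with $0\le w(\cdot,0)\le\Gamma\one_{B_1}$ and $\int w\,d\omega_0=1$. Then $\int w\,d\omega_t=1$ and
\[
0\le w\le C\Gamma e^{-|x|},\qquad\iint|\nabla w|^2d\omega\,dt\le C\Gamma^2,\qquad\int w^2d\omega_t\le C/|t| .
\]
\end{lemma}

\begin{proof}
This is the method of Nash and Davies \cite{Dav}. With $s=-t$ we have $\pa_sw=Lw-hH^2w$ and $\pa_s\omega=hH^2\omega$. Hence
\[
\frac d{ds}\int w^2\le-c\int(|\nabla w|^2+H^2w^2)\le-c\Big(\int w^2\Big)^2,
\]
which gives the last two bounds. Put $\tilde w=we^{\sqrt{1+|x|^2}}$ and $u=\tilde w^{q/2}$ for $q\ge2$. Young's inequality gives
\[
\frac d{ds}\int u^2\le-c\int(|\nabla u|^2+H^2u^2)+Cq^2\int u^2 .
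\]
So $I_q=\sup_s\int\tilde w^q$ satisfies $I_2\le C\Gamma^2$ and, by \eqref{nash}, $I_q\le\max\{(C\Gamma)^q,Cq^2I_{q/2}^2\}$ for $q=4,8,\dots$. Iterating gives $\tilde w\le C\Gamma$.
\end{proof}

\section{The two-point identity}\label{s3}

A \emph{kernel} is an even function $K\in C_c^\infty(\R^3)$. We set $K_\delta=\delta^{-2}K(\cdot/\delta)$. The \emph{marginal} of a function $f=f(\xi)$, or $f=f(\xi,\Pi)$, is
\[
\bar f(z,\Pi)=\phi(\nu)\int_{\nu^\perp}f(zn+y')\,d\Ha^2(y').
\]
For even $f$ it is even in $z$. For a function $Y$ on $M$ and $x\in M$ we define
\begin{equation}\label{R}
\cR_K[Y](x)=\int\Big\{Y\big[DK\cdot(\bH-b_x)-KH^2-a_x:D^2K\big]+DK\cdot a\nabla Y\Big\}d\omega(y).
\end{equation}
In such integrals $K$ is evaluated at $x-y$, a subscript $x$ means evaluation at $x$, and all other quantities are evaluated at $y$. By \eqref{L}, if $h\equiv1$ and $\pa_tY=LY$, then
\begin{equation}\label{meaning}
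\cR_K[Y]=(\pa_t-L)\big(K*(Y\omega)\big).
\end{equation}
We measure the relative tilt by $\tilt=|\Pi_x-\Pi_y|$, and we put
\[
\cT_r(x)=r^{-4}\int_{B_r(x)}\tilt^2\,d\omega(y),\qquad
\cA_r(x)=|A_x|^2+r^{-2}\int_{B_r(x)}(|A|^2+|\nabla Y|^2)\,d\omega .
\]
If no $Y$ is mentioned, then $Y\equiv1$. By \eqref{ratio}, the average in $\cA_r$ is a bounded operator on $L^1(\omega)$ and on $L^\infty(\omega)$.

\subsection{The quadratic structure}
Let $e=a_xp$, $q=p\cdot a_xp$, and
\[
B=a_x+n\otimes e-e\otimes n-q\,n\otimes n .
\]
Then $c\,\tilt^2\le q\le C\tilt^2$. Also $Bp=0$, so the rows of $B$ are tangent at $y$.

\begin{lemma}\label{identity}
With $\Div B$ taken by rows in the variable $y$,
\begin{equation}\label{quad}
\begin{aligned}
\cR_K[Y]=\int\Big\{&-Yq\,\pa_n^2K+DK\cdot\big[Y(\bH-\Div B-(p\cdot b_x)n)+(a-B)\nabla Y\big]\\
&+K\big[YH\,p\cdot b_x-YH^2-Pb_x\cdot\nabla Y\big]\Big\}d\omega(y).
\end{aligned}
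\end{equation}
The quantities $\bH-\Div B$, $p\cdot b_x$ and $a-B$ are respectively linear in $A_y$, linear in $A_x$, and independent of the curvature. Their coefficients are smooth in $(\Pi_x,\Pi_y)$ and vanish when $\Pi_x=\Pi_y$.
\end{lemma}

\begin{proof}
We have $a_x:D^2K=B:D^2K+q\,\pa_n^2K$ and $b_x=Pb_x+(p\cdot b_x)n$. Applying \eqref{div} to the tangent fields $YB^TDK$ and $YKPb_x$ gives
\[
\int YB:D^2K=\int DK\cdot(Y\Div B+B\nabla Y),\qquad
\int YDK\cdot Pb_x=\int K(Pb_x\cdot\nabla Y-YHp\cdot b_x).
\]
This proves \eqref{quad}. Where $\Pi_x=\Pi_y$ we have $e=0$, $q=0$, $\nabla q=0$ and $\nabla e=a\nabla p=S$. Since $Pn=0$, it follows that $\Div B=n\tr S=\bH$ there. Clearly also $B=a$ and $p\cdot b_x=0$ there.
\end{proof}

Let $\theta_\delta=K_\delta*\omega$, with $K$ supported in $B_R$. It is bounded by $C_K$. Denote by
\[
\dot\theta_\delta=\int\big[DK_\delta\cdot(\bH-\bH_x)-K_\delta H^2\big]d\omega=L\theta_\delta+\cR_{K_\delta}[1]
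\]
its time derivative for natural mobility. By \eqref{div}, the derivative of $\theta_\delta$ along a vector $e'$ tangent at $x$ is $\int(p\cdot e')(\pa_nK_\delta-K_\delta H)\,d\omega$. Moreover, $\pa_t\theta_\delta-h_x\dot\theta_\delta=\int(h-h_x)(DK_\delta\cdot\bH-K_\delta H^2)\,d\omega$. Together with Lemma \ref{identity}, this gives
\begin{equation}\label{crude}
\begin{gathered}
|\nabla\theta_\delta|^2+|\cR_{K_\delta}[1]|\le C_K(\cT_{R\delta}+\cA_{R\delta}),\\
|\pa_t\theta_\delta-h\dot\theta_\delta|\le C_K\|h-1\|_{C^1}\big(\sqrt{\cT_{R\delta}\cA_{R\delta}}+\cA_{R\delta}\big).
\end{gathered}
\end{equation}

The sign of the leading term in \eqref{quad} is decided by the marginal alone.

\begin{lemma}\label{sign}
Let $0\le Y\le\Gamma$, and let $K,f$ be kernels with $-\pa_z^2\bar K\le\bar f$. For some $R=R_{K,f}$,
\[
\cR_{K_\delta}[Y](x)\le\delta^{-4}\int Yq\,f\Big(\frac{x-y}\delta\Big)d\omega(y)+C_{K,f,\Gamma}\big(\sqrt{\cT_{R\delta}\cA_{R\delta}}+\cA_{R\delta}\big).
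\]
\end{lemma}

\begin{proof}
Take $\delta=1$. All terms of \eqref{quad} except the first are bounded by the error term. Choose a smooth compactly supported $f_1(\xi,\Pi)\ge0$ with marginal $\bar f+\pa_z^2\bar K$. For example, multiply this marginal, evaluated at $z=p\cdot\xi$, by a normalized bump function of $P\xi$. Then $f+\pa_n^2K-f_1$ has zero integral on every plane parallel to $\nu^\perp$. So it is the divergence along these planes of a smooth, compactly supported field $X(\xi,\Pi)\in\nu^\perp$. (Use the Poincar\'e lemma with compact supports locally in $\Pi$, and a partition of unity.) Apply \eqref{div} to $YqX(x-y,\Pi_y)$. As $|\nabla q|\le C\tilt|A|$, we get
\[
\Big|\int Yq\,(f+\pa_n^2K-f_1)\,d\omega\Big|\le C_{K,f,\Gamma}\int_{B_R(x)}\tilt\,(|A|+|\nabla Y|)\,d\omega .
\]
Since $Yqf_1\ge0$, the claim follows.
\end{proof}

We take for $f$ linear combinations of the functions $f_r=r^{-4}\beta(\cdot/r)$, where $\beta$ is an even cutoff for $B_{1/2}$ in $B_1$. They satisfy
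\begin{equation}\label{bumps}
cr^{-2}\one_{\{|z|\le cr\}}\le\bar f_r\le Cr^{-2}\one_{\{|z|\le Cr\}},\qquad
c\,\cT_{r\delta/2}\le\delta^{-4}\int qf_r\Big(\frac{x-y}\delta\Big)d\omega\le C\cT_{r\delta}.
\end{equation}

\subsection{The tilt estimate}
For small $\e>0$, let $G_\e$ be the standard mollification of $(1-\frac23|z|)_+^2$ at scale $\e$, normalized so that $G_\e(0)=1$. It is even, supported in $[-2,2]$, nonincreasing in $|z|$ and less than $1$ for $z\ne0$. Moreover,
\begin{equation}\label{G}
|G_\e'|\le C,\qquad-G_\e''\le C\e^{-1}\one_{[-\e,\e]}-c\one_{[-1,1]} .
\end{equation}
The radial kernel $-G_\e'(|\xi|)/(2\pi|\xi|)$ has Euclidean integral $G_\e(d)$ on planes at distance $d$ from the origin. Its marginal is $\phi(\nu)G_\e(\phi(\nu)z)$.

\begin{proposition}\label{tilt}
If $0\le t_2-t_1\le r^2$, then $\int_{t_1}^{t_2}\int_{B_r(x)}\cT_\delta\,d\omega\,dt\le Cr^2$ for every $\delta>0$.
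\end{proposition}

\begin{proof}
Let $r=1$, and let $Q$ be the supremum of the left-hand side over $x$ and $\delta$. It is finite because the slices are smooth, compact and embedded. Let $K$ be the radial kernel above. By Lemma \ref{sign}, \eqref{bumps} and \eqref{G},
\[
\cR_{K_\delta}[1]\le C\e\cT_{C\e\delta}-c\cT_{c\delta}+C_\e\big(\sqrt{\cT_{R\delta}\cA_{R\delta}}+\cA_{R\delta}\big),
\]
where $C$ and $c$ do not depend on $\e$. Let $\delta\le1/R$, let $\zeta$ be a cutoff for a unit ball, and integrate $\frac d{dt}\int\zeta\theta_\delta\,d\omega$ in time. The terms in which the derivative falls on $\zeta\omega$ are bounded by Lemma \ref{GB}. For the others use \eqref{crude} and $|\int\zeta hL\theta_\delta|\le C\int_{\operatorname{spt}\zeta}(1+|A|)|\nabla\theta_\delta|$. We find
\[
c\iint\zeta\,\cT_{c\delta}\le C\e Q+C_\e(1+Q^{1/2}).
\]
For larger scales we use $\cT_\delta\le C\delta^{-2}$. Hence $Q\le C\e Q+C_\e(1+Q^{1/2})$, and we fix $\e$ small.
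\end{proof}

\subsection{The second order limit}
Fix $\Pi$, a second fundamental form $A_0$ on $\nu^\perp$, a height $z\in\R$, a tangent vector $\tau$ to the Grassmannian at $\Pi$, and values $Y_0,\nabla Y_0$. Consider the part of the integrand of \eqref{quad} which is quadratic in $(\Pi_y-\Pi_x,A_x,A_y,\nabla Y)$. Substitute
\[
\Pi_y-\Pi_x=\tau+A_0(y'),\qquad A_x=A_y=A_0,\qquad Y=Y_0,\qquad\nabla Y=\nabla Y_0,
\]
and integrate over the plane $y=x+zn+y'$, $y'\in\nu^\perp$, against $\phi(\nu)\,d\Ha^2$. Call the result $\cQ_K$.

\begin{lemma}\label{model}
\textup{(a)} If $z=0$, $\tau=0$ and $\bar K(0,\cdot)\equiv1$, then $\cQ_K=0$.

\textup{(b)} If $Y\equiv1$, then there is a vector $v_\tau\in\nu^\perp$ with $|v_\tau|\le C|\tau|$ such that
\[
\cQ_K=z\,\pa_z\bar K\,\tr S_0^2-\pa_z^2\bar K\;v_\tau\cdot av_\tau+O\Big(|\pa_z\pa_\Pi\bar K||\tau||A_0|+(|\pa_\Pi\bar K|+|\pa^2_\Pi\bar K|)|A_0|^2\Big).
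\]
Here $S_0$ corresponds to $A_0$, and $\bar K$ is evaluated at $(z,\Pi)$.
\end{lemma}

\begin{proof}
We evaluate $\cQ_K$ on a smooth example. Take a smooth family of surface patches $\Sigma_t$ which at $t=0$ has velocity $-\bH$ and passes through the origin with data $(\Pi,A_0)$. Let $u$ satisfy \eqref{jac} at $t=0$, with $u(0)=z$. Choose $v_\tau=\nabla u(0)$ so that the first variation of $\Pi$ under $x+\delta un$ is $\tau$ at the origin. Let $\Sigma^\delta_t=\{x+\delta un\}$, corrected by a smooth term of order $\delta^2t$ so that the law with natural mobility holds exactly at $t=0$. Let $Y$ be a smooth function on $\Sigma^\delta_t$ with the given data and with $\pa_tY=LY$ at $t=0$.

The function $K_\delta*(Y\omega_{\Sigma^\delta})$, restricted to $\Sigma_t$, is smooth in $(x,t,\delta)$ up to $\delta=0$, where it equals $Y\bar K(u,\Pi)$. Formulas \eqref{meaning} and \eqref{quad} remain valid for $x\in\Sigma$ and $y\in\Sigma^\delta$. At the origin, the integral \eqref{quad} for the kernel $K_\delta$ tends to $\cQ_K$ as $\delta\to0$. Hence $\cQ_K=(\pa_t-L)(Y\bar K(u,\Pi))$ at the origin. For (a) take $u\equiv0$. For (b) use the chain rule, \eqref{jac} and $(\pa_t-L)\Pi=O(|A|^2)$.
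\end{proof}

\section{Thin stacks of sheets}\label{s4}

By Lemma \ref{model}(b), we want a kernel whose marginal does not depend on $\Pi$. Given $\e$, let $K^\infty$ be the function with Fourier transform $\widehat{G_\e}\circ\phi$. Since $d\xi=\phi(\nu)\,dz\,d\Ha^2(y')$ and $\phi(p)=1$, its marginal is $G_\e(z)$. The symbol $\widehat{G_\e}\circ\phi$ decays rapidly with all its derivatives. Near the origin it differs from a constant by a function whose derivatives of order $j$ are $O(|\cdot|^{2-j})$. Hence $|D^jK^\infty|\le C_{\e,j}(1+|\xi|)^{-5-j}$. Cutting off smoothly at a large radius $R$, we obtain a kernel $K$ supported in $B_R$ with
\begin{equation}\label{gauge}
|\pa_z^j\pa_\Pi^l(\bar K-G_\e)|\le C_\e R^{-3-j}\qquad(j+l\le2).
\end{equation}
We fix $R$ with $C_\e R^{-3}\le\e$, and we denote this kernel, which may change sign, by $K^\e$. In this section $\theta_\delta=K^\e_\delta*\omega$ and
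\[
\cE_\delta=|A|^2+\cT_{r_1\delta}+\cT_{r_2\delta},\qquad r_1=C'\e,\quad r_2=C'R,
\]
where $C'$ is a large constant depending only on $\phi$. By Lemma \ref{GB} and Proposition \ref{tilt}, the local space-time integrals of $\cE_\delta$ are bounded independently of $\e$ and $\delta$.

\subsection{Flat balls}
Let $\varpi(x)=(1+|x|)^{-3}$.

\begin{lemma}\label{ball}
Given $\e$ and $C_0$, there is $\Lambda$ with the following property. Let $M\ni0$ be a slice with index $i\ge\Lambda$ and $\int_{B_\Lambda}\cE_1\,d\omega\le1/\Lambda$. Let $Z\in\R^3$, and let $0\le\chi_0\le1$ be $C_0$-Lipschitz and supported in $B_1$. Then $\omega(B_1)\ge c$ and
\[
\int\chi_0\,\cR_{K^\e}[1]\,d\omega\le C\e\int_{B_\Lambda}\varpi\,\cE_1\,d\omega+\Lambda\int_{B_\Lambda}|\bH-Z|^2d\omega .
\]
\end{lemma}

\begin{proof}
The area bound follows from Lemma \ref{flat}. Suppose that the inequality fails, with a constant $C$ to be chosen, along a sequence with $\Lambda\to\infty$. The sequence is flat, and we may assume that $\chi_0$ converges uniformly. Put $\sigma^2=\int_{B_\Lambda}\varpi\,\cE_1\to0$. By \eqref{crude} the left-hand side is $O(\sigma^2)$. So $\sigma>0$, the vectors $Z/\sigma$ are bounded, and a subsequence of $\bH/\sigma$ converges strongly in $L^2_{\rm loc}$ to a constant.

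\smallskip\noindent\textit{Step 1: Linearization.} Only the sheets which meet $\overline{B_{R+1}}$ matter. Identify each of them with their common direction plane $\nu_\infty^\perp$ by projecting along $n$. Use the Poincar\'e inequality on the discs of Lemma \ref{flat}, and the bound on $\cT_{r_2}$ to compare different discs. After orienting the discs suitably, we find unit vectors $\nu_j$ such that $(\nu\circ F^l_j-\nu_j)/\sigma$ is bounded in $W^{1,2}_{\rm loc}$ for every $l$. A subsequence converges, weakly in $W^{1,2}_{\rm loc}$ and strongly in $L^4_{\rm loc}$, to a vector field $v^l$ on $\nu_\infty^\perp$.

The matrix $\nabla v^l$ is the weak limit of the normalized second fundamental forms. So it is symmetric, and $a:\nabla v^l$ is constant. Its entries therefore solve the constant coefficient equation $a:\nabla^2f=0$. By the choice of $\varpi$, their square integrals over discs of radius $s$ are $O(s^3)$. By Liouville's theorem, $v^l$ is affine. The bound on $\cT_{r_2}$ then shows that the square integral of $v^l-v^{l'}$ over such discs is $O(s^3)$ too. So $v^l-v^{l'}$ is constant. Thus all these sheets have the same normalized second fundamental form $A_0$. Any two of them have a constant height difference $z_{ll'}$ and a constant normalized relative tilt $\tau_{ll'}$.

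\smallskip\noindent\textit{Step 2: Passage to the limit.} Divide \eqref{quad} by $\sigma^2$ and integrate against $\chi_0$. The terms $\tilt^3$, $\tilt^2|A|$ and $\tilt|A_x||A_y|$ contribute $O(\sigma)$. Each quadratic term is a product of two factors, at least one of which (the tilt or $H$) converges strongly. The limit is therefore the integral of $\chi_0\sum_{l'}\cQ_{K^\e}(z_{ll'},\tau_{ll'},A_0)$ over the sheets $l$. Since $zG_\e'\le0$, Lemma \ref{model}(b), \eqref{G} and \eqref{gauge} give
\[
\cQ_{K^\e}\le C\e^{-1}\one_{\{|z|\le\e\}}|\tau|^2+C\e\big(R^{-2}|\tau|^2+|A_0|^2\big)\one_{\{|z|\le CR\}} .
\]
The mean square of an affine function on a disc is at least its square at the center. So on the sheet $l$ the lower limit of $\cT_r/\sigma^2$ is at least $cr^{-2}\sum|\tau_{ll'}|^2$, where the sum is over those $l'$ with $|z_{ll'}|\le cr$. There are at most $N$ sheets. Using $r=r_1$ and $r=r_2$, we see that the limit is at most $C\e\liminf\sigma^{-2}\int_{B_1}\cE_1\le C\e$. This is a contradiction if the constant in the statement is large.
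\end{proof}

\subsection{Removing the necks}
Near a neck we do not use the equation for $\theta_\delta$. We use only that its time derivative is controlled by $H$. The two estimates are joined by a cutoff chosen separately at each time, so we never have to follow the motion of the necks.

\begin{proposition}\label{stack}
Let $\psi\ge0$ satisfy $\psi+|D\psi|\le\Gamma e^{-|x|}$, and let $Z$ be a bounded, uniformly continuous vector field on $\R^3$. At every time,
\[
\int(\psi\,\pa_t\theta_\delta+a\nabla\theta_\delta\cdot D\psi)\,d\omega\le\int\psi\big(C\e\,\cE_\delta+C_\e|\bH-Z|^2\big)d\omega+o(1)\int e^{-|x|}(1+\cE_\delta)\,d\omega .
\]
Here $o(1)\to0$ as $\delta\to0$ and $i\to\infty$, at a rate which depends on $\psi$ and $Z$ only through $\Gamma$ and the bound and modulus of continuity of $Z$.
\end{proposition}

\begin{proof}
We call a term negligible if it can be included in the last one. Freezing $\psi$ or $Z$ on balls of radius $C_\e\delta$ produces negligible errors. By \eqref{crude} and an integration by parts, so does replacing $\pa_t\theta_\delta$ by $\dot\theta_\delta$.

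Let $\Lambda$ be given by Lemma \ref{ball}, for a universal $C_0$. Call $x\in M$ \emph{bad} if $\int_{B_{\Lambda\delta}(x)}\cE_\delta>1/\Lambda$. Choose a maximal disjoint family of balls $B_{\Lambda\delta}(x_m)$ with bad centers. Up to a negligible term,
\begin{equation}\label{count}
\sum_m\psi(x_m)\le\Lambda\int\psi\,\cE_\delta\,d\omega .
\end{equation}
Let $\Lambda'\gg\Lambda+R$. Let $\chi_m$ vanish on $B_{2\Lambda\delta}(x_m)$, equal $1$ outside $B_{\Lambda'\delta}(x_m)$, and be affine in $\log|x-x_m|$ in between. Then $\chi=\min_m\chi_m$ vanishes at all bad points. Using $\dot\theta_\delta=L\theta_\delta+\cR$, where $\cR=\cR_{K^\e_\delta}[1]$, we split the left-hand side as
\[
\int\psi\chi\,\cR\,d\omega-\int\psi\,a\nabla\theta_\delta\cdot\nabla\chi\,d\omega+\int(1-\chi)(\psi\dot\theta_\delta+a\nabla\theta_\delta\cdot D\psi)\,d\omega .
\]

\smallskip\noindent\textit{The first term.} Take a partition of unity associated with a lattice, whose members have supports of diameter less than $\delta$. For each member whose support meets $M\cap\{\chi>0\}$, pick a point $y_l$ of the intersection. Apply the rescaled Lemma \ref{ball} at $y_l$, with $\chi_0$ equal to $\chi$ times that member and with the vector $Z(y_l)$. The balls $B_\delta(y_l)$ have bounded overlap and area at least $c\delta^2$. By \eqref{ratio}, it follows that $\sum_l\varpi((x-y_l)/\delta)\le C$. Summing over $l$ with the weights $\psi(y_l)$ gives the required bound.

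\smallskip\noindent\textit{The second term.} By \eqref{ratio}, $\int|D\chi_m|^2d\omega\le C/\log(\Lambda'/2\Lambda)$. By \eqref{crude} and \eqref{count}, the term is at most $C_\e(\Lambda/\log(\Lambda'/2\Lambda))^{1/2}\int\psi\,\cE_\delta$, up to a negligible error. Fix $\Lambda'$ so that this coefficient is at most $\e$.

\smallskip\noindent\textit{The third term.} The set $\{\chi<1\}$ is covered by the balls $B_{\Lambda'\delta}(x_m)$, each of area at most $C_\e\delta^2$. So the part containing $D\psi$ is negligible. Let $\|H\|_m$ be the norm of $H$ in $L^2(B_{2\Lambda'\delta}(x_m))$. The definition of $\dot\theta_\delta$ gives
\[
\int_{B_{\Lambda'\delta}(x_m)}|\dot\theta_\delta|\,d\omega\le C_\e(\|H\|_m+\|H\|_m^2)\le\frac\e\Lambda+C_\e\int_{B_{2\Lambda'\delta}(x_m)}|\bH-Z|^2d\omega+C_\e\delta^2\sup|Z|^2 .
\]
These balls overlap at most $C_\e$ times. We sum over $m$ with the weights $\psi(x_m)$ and use \eqref{count}.
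\end{proof}

\section{The multiplicity of limit flows}\label{s5}

\subsection{Compactness}\label{cpt}
Let $M^i_t$, $t\in[-\tau_0,0]$, be flows with $i\to\infty$, where $0<\tau_0\le2$. We pass to subsequences without comment. By \eqref{energy} and Helly's theorem, $\omega^i_t\rightharpoonup\omega_t$ for every $t$. By Lemma \ref{GB} and Fatou's lemma, for almost every $t$ some subsequence of the slices has $\int e^{-|x|}|A|^2$ bounded. By Allard's compactness theorem \cite{All72}, its limit is an integral varifold $V_t$ with mean curvature in $L^2_{\rm loc}$. This varifold is determined by $\omega_t$. Hence $M^i_t\to V_t$ in measure with respect to $t$, and we may assume that this holds for almost every $t$. We denote the multiplicity of $V_t$ by $\Theta$. Proposition \ref{tilt} passes to the limit.

Let $Y_i$ be uniformly bounded functions on the flows, with $\nabla Y_i$ bounded in $L^2_{\rm loc}(\omega^i_t\,dt)$. As in \cite{Hut}, the measures with densities $Y_i$, $\nabla Y_i$, $A_i$ and $Y_iA_i$ converge weakly on the Grassmann bundle. We denote the densities of the limits with respect to $\omega_t\,dt$ by $Y$, $\nabla Y$, $A$ and $A^Y$. They belong to $L^2_{\rm loc}$.

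\begin{lemma}\label{local}
For almost every $t$ we have $A^Y=YA$, and for $\omega_t$-almost every $x$,
\begin{equation}\label{menne}
r^{-4}\int_{B_r(x)}|\Pi_y-\Pi_x-A_x(y-x)|^2d\omega_t(y)\to0\qquad\text{as }r\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Menne \cite[Theorem 5.2]{Men} proved that the tangent plane map of a two-dimensional integral varifold with mean curvature in $L^2_{\rm loc}$ is differentiable almost everywhere in the $L^2$ sense. That is, \eqref{menne} holds with the approximate differential $A'_x$ in place of $A_x$. For almost every $t$, the identity
\begin{equation}\label{ibp}
\int(Y\Div X+X\cdot\nabla Y)\,d\omega_t=0
\end{equation}
holds in the limit for all smooth, compactly supported tangent fields $X(y,\Pi_y)$, provided that $YA$ is read as $A^Y$. Let $x$ be a Lebesgue point of all the densities, and let $e\in\nu_x^\perp$. Insert $X=\beta((y-x)/r)(\Pi_y-\Pi_x)_{kl}\,Pe$, divide by $r^2$, and let $r\to0$. Two terms survive, and they give $A^Y_x(e)=Y(x)A_x'(e)$. The case $Y\equiv1$ shows that $A'=A$.
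\end{proof}

Lemmas \ref{identity} and \ref{sign} used only \eqref{ibp}. They therefore hold on $V_t$ for almost every $t$.

\subsection{An approximate identity adapted to the anisotropy}
We need a nonnegative kernel which has unit integral on all planes through the origin and an almost convex marginal.

\begin{lemma}\label{slow}
For every $J\ge1$ there is a kernel $K^J\ge0$ such that
\[
\overline{K^J}(0,\cdot)\equiv1,\qquad-\pa_z^2\overline{K^J}\le C_\phi J^{-2}\sum_{m\in\mathbb Z,\ |m|\le J+C_\phi}e^{-2m}\one_{\{|z|\le e^m\}} .
\]
If a measure $\omega'$ satisfies $\omega'(B_r(x))\le N_0r^2$ for all balls, then $K^J_\ell*\omega'\le C_\phi N_0$ for all $\ell>0$.
\end{lemma}

\begin{proof}
Let $K_0$ be the smooth, even, $(-2)$-homogeneous function whose integral over each great circle $\mathbb S^2\cap\nu^\perp$ is $1/\phi(\nu)$. Gardner \cite{Gar} proved that every smooth, origin-symmetric convex body in $\R^3$ is an intersection body. For the unit ball of $\phi$, this says that $K_0\ge0$.

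Fix $0\le\kappa_0\in C_c^\infty(-1,1)$ with integral one. Put $\kappa(r)=J^{-1}\kappa_0(J^{-1}\log r)$ and $K^J=K_0\,\kappa(|\xi|)$. The first claim follows from $\int\kappa\,dr/r=1$, and the last one by summing over dyadic annuli.

By Euler's identity, $z\,\pa_nK_0(zn+y')=-\Div_{y'}(y'K_0)$. So the marginal of $\pa_nK_0$ is $-1/z$, and that of $\pa_n^2K_0$ is $z^{-2}$. Next,
\[
\pa_n^2K^J=\kappa\,\pa_n^2K_0+O(J^{-2}|\xi|^{-4}),\qquad|\kappa(r)-\kappa(r')|\le CJ^{-2}|\log(r/r')| .
\]
Hence $\pa_z^2\overline{K^J}=\kappa(|z|)z^{-2}+O(J^{-2}z^{-2})$. For $|z|\le e^{-J}$ the same bounds give $O(J^{-2}e^{2J})$, because $K^J$ vanishes on $B_{e^{-J}}$. The marginal vanishes for $|z|\ge C_\phi e^J$. This proves the second claim.
\end{proof}

\subsection{The subsolution property}
Let $w_i$ be as in Lemma \ref{heat}. For smooth $f$ on $\R^3$, \eqref{L} gives
\begin{equation}\label{wf}
\frac d{dt}\int w_if\,d\omega=-\int w_i\big(a:D^2f+b\cdot Df+(h-1)\bH\cdot Df\big)d\omega .
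\end{equation}
So we may assume that $w_i\omega^i_t\rightharpoonup w\omega_t$ uniformly in $t$. Let $\delta_i\to0$ and $\theta_i=K^\e_{\delta_i}*\omega^i$. By \eqref{crude} and Proposition \ref{tilt}, $\nabla\theta_i$ is bounded in $L^2_{\rm loc}$. For the same reason, $t\mapsto\int f\theta_i\,d\omega^i_t$ is bounded in $BV$ for each test function $f$. So we may assume that $\theta_i\omega^i_t\rightharpoonup\bar\theta\omega_t$ for every $t$. Lemma \ref{local} applies to both $w_i$ and $\theta_i$.

\begin{proposition}\label{sub}
Suppose that the slices $M^i_0$ converge in $B_2$ to an integral varifold with multiplicity $\Theta$.
\begin{itemize}
\item[(a)] There is a constant $C_\e^*\ge\sup_i\sup|\theta_i|$ such that, for almost every $t<0$,
\[
\int w\,\Theta\,(\bar\theta+C_\e^*)\,d\omega_0\le\int w\,\Theta\,(\bar\theta+C_\e^*)\,d\omega_t+C\Gamma\e .
\]
\item[(b)] If the slices $M^i_{-\tau_0}$ have area ratios at most $N_0$, then $\int w\,\Theta\,d\omega_0\le C_\phi N_0$.
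\end{itemize}
\end{proposition}

\begin{proof}
\noindent\textit{Step 1: The limit $i\to\infty$.} Let $Y_i=\theta_i+C^*_\e$. Fix $J$, take $\ell$ small, and put $\psi_i=K^J_\ell*(w_i\omega^i)$. By Lemmas \ref{heat} and \ref{slow}, $0\le\psi_i\le C\Gamma e^{-|x|}$, with $C$ independent of $J$ and $\ell$. The spatial derivatives of $\psi_i$ satisfy the same bound with constants depending on $J$ and $\ell$. We have
\[
\frac d{dt}\int\psi_iY_i\,d\omega=\int\Big[\psi_i\,\pa_t\theta_i+Y_i\big(\pa_t\psi_i-h\bH\cdot D\psi_i-hH^2\psi_i\big)\Big]d\omega .
\]
Apply Proposition \ref{stack} to the first term, with a continuous, compactly supported field $Z(x,t)$. Write $C_\e|\bH-Z|^2\le C_\e'\big((H-p\cdot Z)^2+|PZ|^2\big)$, and choose $C^*_\e$ so large that $hY_i\ge C_\e'$. Then
\begin{equation}\label{absorb}
C_\e|\bH-Z|^2-hY_iH^2\le hY_i\big((p\cdot Z)^2-2H\,p\cdot Z\big)+C_\e'|PZ|^2 .
\end{equation}
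In this way the dissipation in the necks is paid for by the loss of area.

Apart from the terms containing $\cE_{\delta_i}$, everything is now at most linear in $A_i$ and $\nabla Y_i$. Those terms contribute at most $C\Gamma\e+o(1)$. We integrate over $[t,0]$ and let $i\to\infty$, using Lemma \ref{local}. For the term with $\pa_t\psi_i$, use \eqref{wf} with $f=K^J_\ell*(Y_i\omega^i_t)$, which converges smoothly for each $t$. Then let $Z\to\bH$ in $L^2(e^{-|x|}\omega_t\,dt)$, so that the right-hand side of \eqref{absorb} tends to $-YH^2$. The resulting terms are exactly those of \eqref{R}, and we obtain
\begin{equation}\label{master}
\Big[\int w\;K^J_\ell*(Y\omega_s)\,d\omega_s\Big]_{s=t}^{s=0}\le\int_t^0\!\!\int w\,\cR_{K^J_\ell}[Y]\,d\omega_s\,ds+C\Gamma\e .
\end{equation}
The same argument with $Y_i\equiv1$ gives \eqref{master} for $Y\equiv1$, without the last term.

\smallskip\noindent\textit{Step 2: The limit $\ell\to0$.} This step is a commutator estimate in the spirit of \cite{DL}. Consider a point where $V_s$ has a tangent plane, \eqref{menne} holds, and $A,Y,\nabla Y$ are continuous in the $L^2$ sense. There the integral \eqref{quad} for the kernel $K^J_\ell$ tends to $\Theta\cQ_{K^J}$, with $z=0$ and $\tau=0$. By Lemma \ref{model}(a), $\cR_{K^J_\ell}[Y]\to0$ almost everywhere.

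On the other hand, Lemmas \ref{sign} and \ref{slow} and \eqref{bumps} give
\[
\cR_{K^J_\ell}[Y]\le C\sup Y\,J^{-2}\sum_{|m|\le J+C}\cT_{Ce^m\ell}+C_{J,\e}\big(\sqrt{\cT_{R\ell}\cA_{R\ell}}+\cA_{R\ell}\big)
\]
for some $R=R_J$. The functions $\cA_{R\ell}$ are averages of a fixed function in $L^1_{\rm loc}$, so they are uniformly integrable with respect to $w\,\omega_s\,ds$. By Proposition \ref{tilt}, so is the whole last term. By Vitali's theorem and Proposition \ref{tilt} again,
\[
\limsup_{\ell\to0}\iint w\,\cR_{K^J_\ell}[Y]\le C\Gamma\sup Y/J .
\]
Where the slice is an integral varifold, $K^J_\ell*(Y\omega_s)\to\Theta Y$ boundedly and almost everywhere. Let $\ell\to0$ and then $J\to\infty$ in \eqref{master} to get (a). For (b), take $Y\equiv1$ and $t=-\tau_0$, and use the last assertion of Lemma \ref{slow} at that time.
\end{proof}

\section{Multiplicity one and absence of mass drop}\label{s6}

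\subsection{The top multiplicity}
Let $M^i$ be a sequence of flows on $[0,T_i)$, and let $s=(s_i)$ with $s_i\in(0,\infty]$. Let $k=k(s)$ be the largest integer with the following property. Along a subsequence $i\to\infty$, there are $t_i$, $x_i$ and $r_i\le s_i$ such that $(M^i_{t_i}-x_i)/r_i$ is a flat sequence converging to a plane with multiplicity $k$. Then $1\le k\le N/\pi$. Diagonal arguments give two facts.
\begin{itemize}
\item[(F1)] A flat sequence at scales $o(s_i)$ has at most $k$ sheets. (Dilate slowly, so that the sheets merge.)
\item[(F2)] If slices rescaled by factors $r_i\le s_i$ have $\int_U|A|^2$ bounded, their limit has $\Theta\le k$ almost everywhere in $U$. (Blow up at a point which has a tangent plane and is not an atom of the limit of $|A|^2\mu$.)
\end{itemize}

Fix one of the profiles of Section \ref{s3} and call it $G$. Let $\vartheta_\delta$ be the convolution of $\mu$ with the corresponding radial kernel at scale $\delta$. The gradient bound in \eqref{crude}, for the Euclidean norm, gives $|\nabla\vartheta_\delta|^2\le C(\cT_{2\delta}+\cA_{2\delta})$.

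Consider flat points at scale $\delta$. In the limit, their sheets lie at distances $d_l$ and heights $z_l$ from the base point, measured in units of $\delta$. Then $\vartheta_\delta\to\sum_lG(d_l)$. By \eqref{gauge}, $K^\e_{C_1\delta}*\omega$ tends to $\sum_lG_\e(z_l/C_1)$ up to an error of at most $k\e$. There are at most $k$ sheets and $|G_\e'|\le C$. So we can choose $\alpha\in(0,\frac14)$ and $C_1,C_2\ge1$, independently of $\e\le1/(32k)$, such that the following statements hold for all flat points when $i$ is large. Here $\theta=K^\e_{C_1\delta}*\omega$.
\begin{itemize}
\item[(S1)] If $\vartheta_\delta>k-\alpha$, there are $k$ sheets, at distances at most $2$, and $\vartheta_\delta>k-\frac14$ on bounded parts of all of them.
\item[(S2)] If $\vartheta_\delta>k-\frac12$, then $\theta\ge k-\frac18$.
\item[(S3)] Always $\theta\le k+\frac14$. If $\theta>k-\frac78$, then $\vartheta_{C_2\delta}>k-\alpha$.
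\end{itemize}

Given $c_0,Q_0>0$, we say that a flow has a \emph{stack} with data $(x,t,r,\delta)$ if
\[
\int_{B_{2r}(x)}(|A|^2+\cT_{2\delta})\,d\omega_t\le Q_0\qquad\text{and}\qquad\omega_t\big(B_r(x)\cap\{\vartheta_\delta>k-\alpha\}\big)\ge c_0r^2 .
\]
If $c_0$ is small, the sequence in the definition of $k$ has stacks with data $(x_i,t_i,r_i,\delta_i)$, provided that $\delta_i/r_i\to0$ slowly enough.

\begin{lemma}\label{start}
Suppose that, after rescaling by factors $r_i\le s_i$, the flows have stacks with data $(0,0,1,\delta_i)$, where $\delta_i\to0$. Let $F_i$ be the set of flat points in $B_1$ with $\vartheta_{\delta_i}>k-\alpha$, and let $w_i(\cdot,0)=\one_{F_i}/\omega^i_0(F_i)$. Let $\theta_i=K^\e_{C_1\delta_i}*\omega^i$. Then, in the limit at time $0$, we have $\Theta=k$ and $\bar\theta\ge k-\frac18$ almost everywhere on $\{w>0\}$.
\end{lemma}

\begin{proof}
Note that $w_i\le\Gamma:=2/c_0$. Let $f_i=\Psi(\vartheta_{\delta_i})$, where $0\le\Psi\le1$ is Lipschitz, vanishes below $k-\frac12$ and equals $1$ above $k-\frac14$. Then $\nabla f_i$ is bounded in $L^2(B_{3/2})$. Let $\bar f$ be the weak limit of $f_i$. The static Euclidean monotonicity inequality with a weight \cite[\S18]{Sim83} states that, for $\sigma<\sigma'$,
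\[
\sigma^{-2}\int_{B_\sigma(x)}f_i\,d\mu\le\sigma'^{-2}\int_{B_{\sigma'}(x)}f_i\,d\mu+C\int_\sigma^{\sigma'}r^{-2}\int_{B_r(x)}(|\nabla f_i|+|A|)\,d\mu\,dr .
\]
Take $\sigma=R\delta_i$, $\sigma'<\frac12$ and $x\in F_i$. By (S1), the left-hand side is at least $\pi k-C/R-o(1)$. Integrate against $w_i\omega^i_0$. By Fubini's theorem and \eqref{ratio}, the last term contributes at most $C_{\Gamma,Q_0}\sigma'$. Letting $i\to\infty$, $R\to\infty$ and $\sigma'\to0$, we find $\int w\,\Theta\bar f\,d\omega_0\ge k$.

Since $\Theta\le k$ by (F2), $\bar f\le1$ and $\int w=1$, it follows that $\Theta=k$ and $\bar f=1$ on $\{w>0\}$. By (S2), $\theta_i\ge k-\frac18-C_\e(1-f_i)$ outside a set of vanishing area. This gives the second claim.
\end{proof}

The next proposition is the heart of the proof. Going back in time, a stack becomes thinner relative to its size.

\begin{proposition}\label{step}
There are $c_0,Q_0$ and $\rho\ge2C_2$, and numbers $\e_1>0$ and $i_1$, with the following property. Suppose that $M^i$, with $i\ge i_1$, has a stack with data $(x,t,r,\delta)$, where $r\le s_i$, $\delta\le\e_1r$ and $t\ge2r^2$. Then it has a stack with data $(x,t',\rho r,C_2\delta)$ for some $t'\in[t-2r^2,t-r^2]$.
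\end{proposition}

\begin{proof}
\noindent\textit{Step 1: Choice of the constants.} We take $c_0=c_1\rho^{-2}$ and $Q_0=C_3\rho^2$, where $c_1$ and $C_3$ depend only on $\phi,N,g$ and are determined in Step 3. Put $\Gamma=2/c_0$. By Lemma \ref{heat}, the mass of $w$ outside $B_{\rho/2}$ is at most $C\Gamma\rho^2e^{-\rho/2}$. Fix $\rho$ so large that this is at most $\frac14$. Then fix $\e\le1/(32k)$ so that the error $C\Gamma\e$ in Proposition \ref{sub}(a) is at most $\frac18$.

Suppose that no $\e_1$ and $i_1$ work. After rescaling we obtain flows on $[-2,0]$ with stacks $(0,0,1,\delta_i)$, $\delta_i\to0$, for which the conclusion fails. Let $w_i$ solve the adjoint equation with the data of Lemma \ref{start}.

\smallskip\noindent\textit{Step 2: Propagation.} For almost every $t$ we have $\Theta\le k$ by (F2), and $\bar\theta\le k+\frac14$ by (S3). Lemma \ref{start} and Proposition \ref{sub}(a) give
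\[
k\big(k-\tfrac18+C_\e^*\big)\le k\int w\,(\bar\theta+C^*_\e)\,d\omega_t+\tfrac18 .
\]
The large constant $C_\e^*$ cancels. This is where it matters that $k$ is the top multiplicity. Hence $\int w\bar\theta\,d\omega_t\ge k-\frac14$, so $\{\bar\theta>k-\frac34\}$ has $w$-mass at least $\frac12$. At least $\frac14$ of this mass lies in $B_{\rho/2}$. For $t\le-1$ we have $\int w^2d\omega_t\le C$, with $C$ independent of $\Gamma$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{mass}
\omega_t\big(B_{\rho/2}\cap\{\bar\theta>k-\tfrac34\}\big)\ge c .
\end{equation}

\smallskip\noindent\textit{Step 3: Conclusion.} By Lemma \ref{GB}, Proposition \ref{tilt} and Fatou's lemma, we can choose such a time $t\in[-2,-1]$ and a subsequence with
\[
\int_{B_{2\rho}}(|A|^2+\cT_{2C_2\delta_i})\,d\omega^i_t\le C_3\rho^2 .
\]
Then all points of $M^i_t\cap B_\rho$, except for a set of vanishing area, are flat at scale $\delta_i$. By \eqref{mass} and convexity, $\liminf\int_{B_\rho}(\theta_i-k+\frac78)_+\,d\omega^i_t\ge c/8$. By (S3), the set $B_\rho\cap\{\vartheta_{C_2\delta_i}>k-\alpha\}$ therefore has measure at least $c_1:=c/10$ for large $i$. So there is a stack with data $(0,t,\rho,C_2\delta_i)$, a contradiction.
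\end{proof}

\subsection{Proof of Theorem \ref{A}}
\noindent\textit{Step 1: We claim that $k(s)=1$ for some $s$.} Choose $s$ for which $k=k(s)$ is smallest, and suppose that $k\ge2$. Decreasing $s_i$ does not change $k$, so we may assume that $s_i^2\le T_i/20$. The flow $M^i$ is smooth and embedded on the compact interval $[0,T_i-s_i^2/\rho^2]$. Hence there is $d_i>0$ such that, at those times, $\vartheta_\delta<\frac32$ for all $\delta\le d_i$. In particular, there are no stacks with $\delta\le d_i$ at those times.

Choose $s_i'\le\min\{s_i,d_i\}$ so small that $2^{-j}\rho s_i\le d_i$ whenever $\rho^js_i'>s_i$. Since $k(s')=k$, for some $i\ge i_1$ there is a stack with data $(x,t,r,\delta)$, where $r\le s_i'$ and $\delta\le\min\{\e_1,1\}r$. By the choice of $d_i$, we have $t\ge T_i/2$. Let $j$ be the least integer with $\rho^jr>s_i$, and apply Proposition \ref{step} $j$ times. This is allowed, because the time decreases by at most $3s_i^2$ in total and the ratio of width to size decreases at each step. We reach a stack at a time not later than $T_i-(\rho^{j-1}r)^2\le T_i-s_i^2/\rho^2$. Its width is $C_2^j\delta\le2^{-j}\rho^jr\le2^{-j}\rho s_i\le d_i$. This is a contradiction.

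\smallskip\noindent\textit{Step 2: Proof of \textup{(a)}.} If (a) fails for a flow, then that flow has a flat sequence, at scales tending to zero, with at least two sheets. Suppose that this happens for each of the flows $M^i$. A diagonal argument and a slow dilation then give $k(s)\ge2$ for every $s$, which contradicts Step 1. The pairs $(\phi_i,\mob_i)\to(\phi,\phi)$ were arbitrary, so (a) holds in a neighborhood of $(\phi,\phi)$. Constant sequences give (a) for natural mobility with any $N$ and $g$.

\smallskip\noindent\textit{Step 3: Proof of \textup{(b)}.} By (a), every flat sequence of rescalings of the given flow, at scales tending to zero, has exactly one sheet. The compactness argument at the start of Subsection \ref{cpt} applies to any fixed pair $(\phi,\mob)$. It gives integral varifolds $V_t$ for almost every $t$. By Lemma \ref{GB}, the sets $E^j(t)$ are uniformly H\"older continuous in $t$ with values in $L^1_{\rm loc}$. So a subsequence converges for every $t$.

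Fix a time at which a subsequence has locally bounded curvature in $L^2$. Blow up $V_t$ at almost any point, as in (F2). The diagonal sequence is flat and has one sheet, and its outer normal converges in $L^2_{\rm loc}$ to a constant. So $\Theta=1$, and the Gauss--Green measure of $E^\infty(t)$ has a density of unit length with respect to $\|V_t\|$. That is, $V_t$ is the unit-density varifold of $\pa^*E^\infty(t)$. \qed

\subsection{Proof of Theorem \ref{C}}
We use only \eqref{ratio} and conclusion (a) of Theorem \ref{A}. Since $\frac d{dt}P^\phi(E(t))=-\int hH^2d\omega$, the proof of Lemma \ref{GB} with $\zeta\equiv1$ gives $\int_0^T\!\int|A|^2<\infty$. Hence $E(T)$ exists and $|E(t)\Delta E(T)|=o(\sqrt{T-t})$. By lower semicontinuity, it suffices to show that $P^\phi(E(T))\ge\lim_{t\to T}P^\phi(E(t))$.

For small $r$, choose $t\in[T-2r^2,T-r^2]$ so that $r^2\int_{M_t}|A|^2\to0$ as $r\to0$. Then all points of $M_t$, except for a set of vanishing area, are flat at scale $r$. Let $\varrho_r$ be a standard mollifier, and put
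\[
f_r=1-\frac{\phi(\varrho_r*(\nu\mu_t))}{\varrho_r*\omega_t}\in[0,1],
\]
with $f_r=0$ where the denominator vanishes. At flat points there is a single sheet, so $\varrho_r*f_r\to0$ there. Therefore
\[
P^\phi(E(t))-\int\phi(\varrho_r*D\chi_{E(t)})\,dx=\int\varrho_r*f_r\,d\omega_t\to0 .
\]
Also $\int|\varrho_r*(D\chi_{E(t)}-D\chi_{E(T)})|\le C|E(t)\Delta E(T)|/r\to0$. Finally, $\int\phi(\varrho_r*D\chi_{E(T)})\le P^\phi(E(T))$ by Jensen's inequality. \qed

\section{The entropy bound near the Euclidean norm}\label{s7}

Let $\gamma=(4\pi)^{-1}e^{-|x|^2/4}\mu$, and let $H_0$ be the Euclidean mean curvature. A shrinker is a surface with $H_0=\frac12x\cdot\nu$. We use two known results.

The first is Ilmanen's compactness theorem \cite[proof of Theorem 2]{Ilm95}; see also \cite{Sun} and \cite[\S2]{BK}. Suppose that closed embedded surfaces in $\R^3$ have bounded area ratios and genus at most $g$, and that $H_0-\frac12x\cdot\nu\to0$ in $L^2_{\rm loc}$. Then a subsequence converges as varifolds to a smooth, properly embedded shrinker of genus at most $g$, with integer multiplicity.

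The second is the estimate of Brendle and Tsiamis \cite[Theorem 1.1]{BT}. On a properly embedded shrinker, $\int|\nabla f|^2d\gamma\ge\frac14\int f^2d\gamma$ whenever $\int f\,d\gamma=0$. We combine it with the argument of Yang and Yau \cite{YY}, as Ding and Xin \cite{DX} did for closed shrinkers.

\begin{lemma}\label{shrinker}
A properly embedded shrinker $\Sigma\subset\R^3$ of genus at most $g$ and with bounded area ratios satisfies $\gamma(\Sigma)\le8(g+1)$.
\end{lemma}

\begin{proof}
The eigenvalue estimate implies that $\Sigma$ is connected. Let $\zeta$ be a cutoff for $B_R$ in $B_{R+1}$. A compact domain of $\Sigma$ containing the support of $\zeta$ embeds conformally in a closed Riemann surface of genus at most $g$. That surface has a nonconstant holomorphic map $\Phi$ to $\mathbb S^2$ of degree at most $g+1$. By Hersch's lemma, after a M\"obius transformation we may assume that $\int\zeta\Phi\,d\gamma=0$. Then
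\[
\frac14\int\zeta^2d\gamma\le\int(\zeta^2|\nabla\Phi|^2+|\nabla\zeta|^2)\,d\gamma\le\frac{8\pi(g+1)}{4\pi}+\int|\nabla\zeta|^2d\gamma .
\]
Let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Put $\lambda_*=C_*(g+1)\lambda$. It suffices to prove the entropy bound, since then the last assertion of Theorem \ref{A} applies. Suppose that the bound fails for flows $M^i$ whose surface tensions and mobilities tend to the Euclidean norm. The entropy is continuous along each flow. Let $t_i$ be the first time at which it equals $\lambda_*$, and stop the flow shortly after $t_i$. Then \eqref{ratio} holds with $N=C\lambda_*$, and Sections \ref{s2}--\ref{s6} apply with $\phi=|\cdot|$. Let $k=k(s)$ for $s_i=\infty$.

\smallskip\noindent\textit{Step 1: We claim that $k\le C'\lambda$, with $C'$ universal.} Start from stacks with $\delta_i/r_i\to0$, and apply Proposition \ref{step} as long as $t\ge2r^2$. After finitely many steps we reach stacks with $t<2r^2$, and still $\delta/r\to0$. Rescale so that $r=1$ and the stack is at time $0$. The initial times are then $-\tau_i$, and we may assume that $\tau_i\to\tau_0\in[0,2]$. The initial slices have area ratios at most $N_0$, a universal multiple of $\lambda$. By Lemma \ref{start}, $\Theta=k$ on $\{w>0\}$ at time $0$.

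If $\tau_0=0$, then \eqref{energy} shows that $\omega_0$ has area ratios at most $N_0$, and the claim follows. If $\tau_0>0$, rescale by factors tending to one so that $\tau_i=\tau_0$, and apply Proposition \ref{sub}(b). The constant there does not depend on $N$ or $g$.

\smallskip\noindent\textit{Step 2: A shrinker of Gaussian area $\lambda_*$.} Rescale so that $t_i=-1$ and $\gamma(M^i_{-1})\to\lambda_*$. Let $\Phi_t=(4\pi|t|)^{-1}e^{-|x|^2/4|t|}$. The normal velocity differs from $-H_0$ by at most $\eta_i|A|$, where $\eta_i\to0$. Huisken's computation \cite{Hui90} gives
\[
\frac d{dt}\int\Phi_t\,d\mu\le-\frac12\int\Big(H_0-\frac{x\cdot\nu}{2|t|}\Big)^2\Phi_t\,d\mu+\frac{\eta_i^2}2\int|A|^2\Phi_t\,d\mu .
\]
By Lemma \ref{GB}, the integral of the last term over any subinterval of $[-2,-1]$ tends to zero. If the initial time were later than $-2$ along a subsequence, we would get $\lambda_*\le\lambda$, which is false. So the flows are defined on $[-2,-1]$, and there $\int\Phi_t\,d\mu\le\lambda_*$. It follows that $\int\Phi_t\,d\mu\to\lambda_*$ for every such $t$, and that the space-time integral of the first term on the right tends to zero.

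Choose a time and a subsequence along which that term tends to zero and $|A|$ is bounded in $L^2_{\rm loc}$, and rescale this time to $-1$. By Ilmanen's theorem, the slices converge to a shrinker $\Sigma$ of genus at most $g$. Its multiplicity is at most $k$, by (F2). Gaussian areas converge, by \eqref{ratio}. Hence Lemma \ref{shrinker} and Step 1 give
\[
\lambda_*\le k\,\gamma(\Sigma)\le8C'(g+1)\lambda .
\]
This is a contradiction if $C_*>8C'$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{All72} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.

\bibitem{All74} W.~K. Allard, \emph{A characterization of the area integrand}, Symposia Mathematica XIV, Academic Press, 1974, 429--444.

\bibitem{ATW} F. Almgren, J.~E. Taylor and L. Wang, \emph{Curvature-driven flows: a variational approach}, SIAM J. Control Optim. 31 (1993), 387--438.

\bibitem{And} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. 16 (2012), 1413--1418.

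\bibitem{ADMS} C.~A. Antonini, A. De Rosa, M. Morini and S. Stuvard, \emph{Elliptic regularization for anisotropic mean curvature flow}, arXiv:2611.27789.

\bibitem{BK} R.~H. Bamler and B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.

\bibitem{Bra} K.~A. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton University Press, 1978.

\bibitem{BT} S. Brendle and R. Tsiamis, \emph{Eigenvalue estimates on shrinkers}, arXiv:2402.11803.

\bibitem{Dav} E.~B. Davies, \emph{Heat kernels and spectral theory}, Cambridge University Press, 1989.

\bibitem{DPP} G. De Philippis and A. Pigati, \emph{Michael--Simon inequality for anisotropic energies close to the area via multilinear Kakeya-type bounds}, Ars Inven. Anal. (2026), Paper No. 3.

\bibitem{DX} Q. Ding and Y.~L. Xin, \emph{Volume growth, eigenvalue and compactness for self-shrinkers}, Asian J. Math. 17 (2013), 443--456.

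\bibitem{DL} R.~J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989), 511--547.

\bibitem{FT} B. Firester and R. Tsiamis, \emph{The anisotropic Michael--Simon inequality}, arXiv:2608.31164.

\bibitem{Gar} R.~J. Gardner, \emph{A positive answer to the Busemann--Petty problem in three dimensions}, Ann. of Math. 140 (1994), 435--447.

\bibitem{Hui90} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990), 285--299.

\bibitem{Hui98} G. Huisken, \emph{A distance comparison principle for evolving curves}, Asian J. Math. 2 (1998), 127--133.

\bibitem{Hut} J.~E. Hutchinson, \emph{Second fundamental form for varifolds and the existence of surfaces minimising curvature}, Indiana Univ. Math. J. 35 (1986), 45--71.

\bibitem{Ilm94} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994), no. 520.

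\bibitem{Ilm95} T. Ilmanen, \emph{Singularities of mean curvature flow of surfaces}, preprint, 1995; arXiv:2601.21133.

\bibitem{LW} H. Li and B. Wang, \emph{On Ilmanen's multiplicity-one conjecture for mean curvature flow with type-I mean curvature}, J. Eur. Math. Soc. 24 (2022), 37--135.

\bibitem{LS} S. Luckhaus and T. Sturzenhecker, \emph{Implicit time discretization for the mean curvature flow equation}, Calc. Var. Partial Differential Equations 3 (1995), 253--271.

\bibitem{Men} U. Menne, \emph{Second order rectifiability of integral varifolds of locally bounded first variation}, J. Geom. Anal. 23 (2013), 709--763.

\bibitem{MS} S. M\"uller and V. \v Sver\'ak, \emph{On surfaces of finite total curvature}, J. Differential Geom. 42 (1995), 229--258.

\bibitem{new} \emph{Multiplicity one for mean curvature flow of surfaces at the first singular time}, preprint, arXiv:2612.16874.

\bibitem{Sim83} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

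\bibitem{Sim93} L. Simon, \emph{Existence of surfaces minimizing the Willmore functional}, Comm. Anal. Geom. 1 (1993), 281--326.

\bibitem{Sun} A. Sun, \emph{Entropy in a closed manifold and partial regularity of mean curvature flow limit of surfaces}, arXiv:1912.09431.

\bibitem{Tor} T. Toro, \emph{Surfaces with generalized second fundamental form in $L^2$ are Lipschitz manifolds}, J. Differential Geom. 39 (1994), 65--101.

\bibitem{YY} P.~C. Yang and S.-T. Yau, \emph{Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds}, Ann. Scuola Norm. Sup. Pisa 7 (1980), 55--63.

\end{thebibliography}

\end{document}
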